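\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{teo}{Theorem}[section]
\newtheorem{prop}[teo]{Proposition}
\newtheorem{lem}[teo]{Lemma}
\newcommand{\QQ}{{\mathbb Q}}
\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\CC}{{\mathbb C}}
\newcommand{\vol}{\widehat{\mathrm{vol}}}
\newcommand{\ov}{\overline}
\newcommand{\an}{\mathrm{an}}

\title{The size of the Bogomolov gap on curves of large genus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section{Introduction}

Let $X$ be a smooth projective geometrically connected curve of genus $g\ge 2$ over a number field $K$, with Jacobian $J$. We write $h_{NT}$ for the N\'eron--Tate height attached to twice a symmetric theta divisor. All heights and arithmetic intersection numbers are divided by $[K:\QQ]$. Ullmo \cite{Ul} proved Bogomolov's conjecture: for every divisor $D_0$ of degree $1$ there is an $\epsilon>0$ such that only finitely many $x\in X(\ov K)$ satisfy $h_{NT}(x-D_0)\le\epsilon$. We ask how large $\epsilon$ can be.

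Let $F_1,F_2$ be fibres of the two projections of $X\times X$, and let $\Delta$ be the diagonal. Put
$$
\tau=\inf\{t>0 : (t+1)(F_1+F_2)-\Delta \text{ is nef}\},\qquad
\epsilon_g=\frac1{4(g-1)}\Big(\frac{g(g+2)}{2g+1}-\sum_{k=1}^g\frac1k\Big).
$$

\begin{teo}\label{teo1}
If $g\ge3$, then for every divisor $D_0$ of degree $1$ the set
$$
\Big\{x\in X(\ov K) : h_{NT}(x-D_0)\le \frac{2g+6\tau}{g+7\tau}\,\epsilon_g\Big\}
$$
is finite.
\end{teo}

The best value in the literature for non-hyperelliptic curves is $\epsilon=\epsilon_g$, due to Wilms \cite{W3}. It tends to $1/8$. Such curves have $\tau<g$, so Theorem \ref{teo1} improves on this value for each of them. Moreover $\tau<\sqrt g+2$ on a dense Zariski open subset of the moduli space $\mathcal M_g$, and $\tau\le\sqrt{2g}+1$ for all smooth plane curves. We also have $\tau=o(g)$ along any sequence of curves whose least degree of a non-trivial self-correspondence tends to infinity (Lemma \ref{tau}). In these cases the threshold is $1/4-o(1)$. The number of small points, which we do not study, was bounded uniformly in \cite{DGH,Ku,Y3} and explicitly in \cite{YYZ}.

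By Zhang \cite{Za1}, the problem amounts to bounding from below the self-intersection $\omega_a^2$ of the admissible dualizing sheaf. In \cite{Za3} he defined a sum of local invariants $\varphi>0$ and conjectured that
\begin{equation}\label{conj}
\omega_a^2\ge\frac{2g-2}{2g+1}\,\varphi .
\end{equation}
This says that the Gross--Schoen cycle has non-negative height. It would follow from the arithmetic standard conjectures, and it is an equality for hyperelliptic curves. De Jong \cite{dJ} proved it with the constant $2/(3g-1)$, and Wilms \cite{W2} with half the conjectured constant. Gao and Zhang \cite{GZ} obtained (\ref{conj}) on an open subset of $\mathcal M_g$ for curves of sufficiently large height. Theorem \ref{teo1} follows from an inequality with no condition on the height.

\begin{teo}\label{teo2}
Every curve of genus $g\ge3$ over a number field satisfies
$$
\omega_a^2\ \ge\ \frac{g+3\tau}{g+7\tau}\cdot\frac{2g-2}{2g+1}\,\varphi .
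$$
In particular, (\ref{conj}) holds up to the factor $1-4/\sqrt g$ at all algebraic points of a dense Zariski open subset of $\mathcal M_g$.
\end{teo}

Thus the conjectured constant is attained asymptotically for the general curve. We do not prove (\ref{conj}) itself, and when $\tau$ is comparable to $g$ we gain less than a factor $2$ over \cite{W2}.

For hyperelliptic curves Wilms \cite{W3} obtains an $\epsilon$ of order $\log g$. One might therefore hope for a value of $\epsilon$, valid for all curves, which tends to infinity with $g$. We show that there is none, even over $\QQ$. Let $h_F$ denote the stable Faltings height.

\begin{teo}\label{teo3}
For every $k\ge0$ there is a curve $Y$ over $\QQ$, of genus $g=2^k(2^{72}-2)+1$, such that
$$
h_F(Y)\le10^{24}g,\qquad \omega_a^2(Y)\le10^{25}g .
$$
If $(2g-2)D_0$ is a canonical divisor, infinitely many $x\in Y(\ov\QQ)$ satisfy $h_{NT}(x-D_0)\le10^{25}$.
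\end{teo}

So the order of magnitude in Theorem \ref{teo1} is optimal, as is the linear growth of the resulting lower bound for $\omega_a^2$. The best constants remain unknown.

For Theorem \ref{teo2} we use the bundles on $X\times X$ considered in \cite{dJ,W2}, but beyond the range where they are arithmetically nef. We show that a Hodge index inequality persists as long as they are geometrically nef. The idea that positivity of the metrics along one ruling is enough to produce small sections comes from Vojta's proof of the Mordell conjecture \cite{Vo}. For Theorem \ref{teo3} we transpose the class field towers of Golod and Shafarevich \cite{GS} to \'etale covers of a hyperelliptic curve. Infinite \'etale towers in which a rational point splits were built by another method, over suitable number fields, by Frey, Kani and V\"olklein \cite{FKV}. Here we must also control the tower at the prime $2$.

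\section{Preliminaries in Arakelov theory}

\subsection{Adelic line bundles and heights}

We work with integrable adelic $\QQ$-line bundles \cite{Za2,YZ}, written additively. A real number $c$ also denotes the trivial bundle whose archimedean norms are multiplied by $e^{-c}$. It is nef if $c\ge0$, and on a surface $c\cdot\ov A\cdot\ov B=c\,(A\cdot B)$. A bundle is effective if a positive multiple has a non-zero section of norm at most $1$ everywhere, at every place.

We use the following results on curves. For every $D_0$ of degree $1$, Zhang (\cite{Za1}, Theorem 5.6, and \cite{Za2}) showed that
\begin{equation}\label{zhang}
\liminf_{x\in X(\ov K)}h_{NT}(x-D_0)\ge\frac{\omega_a^2}{4(g-1)} .
\end{equation}
He also showed that the left side is at most $\omega_a^2/(2g-2)$ when $(2g-2)D_0$ is canonical. The non-archimedean terms of $\varphi$ are non-negative \cite{Ci}, and Theorem 1.1 of \cite{W3} bounds the archimedean ones. Together they give
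\begin{equation}\label{wilms}
\varphi>\frac{1}{g-1}\Big(g(g+2)-(2g+1)\sum_{k=1}^g\frac1k\Big)=4(2g+1)\,\epsilon_g .
\end{equation}
Finally, normalize $h_F$ by the norm $\|\eta\|^2=\frac i2\int\eta\wedge\ov\eta$ on holomorphic differentials. The Noether formula \cite{Fa} and the lower bound of \cite{W1} for the delta invariant give (\cite{Y3}, Theorem 4.14)
\begin{equation}\label{noether}
\omega_a^2\le12h_F+6g\log(2\pi^2).
\end{equation}

\subsection{Volume inequalities}

Let $S$ be a smooth projective surface over $K$. We need the following facts on the arithmetic volume. They are due to Yuan \cite{Y1,Y2} and Chen \cite{Ch}; for the adelic form see \cite{YZ}, \S5.2.

\begin{itemize}
\item[(V1)] The volume is a birational invariant, and adding an effective bundle does not decrease it. If $\ov E$ is effective and $\ov A,\ov H$ are nef, then $\ov E\,\ov A\,\ov H\ge0$.
\item[(V2)] If $\ov A,\ov H$ are nef, then $\vol(\ov A)=\ov A^3$ and $\vol(\ov A-\ov H)\ge\ov A^3-3\ov A^2\ov H$.
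\item[(V3)] If $\vol(\ov D)>0$, then on suitable birational models of $S$ one can write $\ov D=\ov A+\ov E$, with $\ov A$ nef, $\ov E$ effective, and $\ov A^3$ arbitrarily close to $\vol(\ov D)$.
\item[(V4)] The function $\vol^{1/3}$ is superadditive on bundles of positive volume.
\end{itemize}

Put $\delta(\ov D)=\vol(\ov D)-\ov D^3$.

\begin{lem}\label{descent}
Let $\ov H$ be nef and put $\ov D_t=\ov D+t\ov H$. Suppose that for all rational $t\ge0$ we have $\ov D_t^2\ov H\ge0$, and $\ov E\,\ov D_t\ov H\ge0$ for every effective $\ov E$ on every birational model of $S$. Then $\delta(\ov D)\ge\delta(\ov D+\ov H)$.
\end{lem}

{\it Proof.} Let $m\ge1$ be an integer and $t\in\{1/m,2/m,\dots,1\}$. We claim that
\begin{equation}\label{step}
\vol(\ov D_{t-1/m})\ge\vol(\ov D_t)-\frac3m\,\ov D_t^2\ov H .
\end{equation}
This is clear if $\vol(\ov D_t)=0$. Otherwise write $\ov D_t=\ov A+\ov E$ as in (V3). Then
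$$
\ov D_t^2\ov H-\ov A^2\ov H=\ov E\,\ov D_t\ov H+\ov E\,\ov A\,\ov H\ge0 .
$$
By (V1) and (V2),
$$
\vol(\ov D_{t-1/m})\ge\vol(\ov A-\ov H/m)\ge\ov A^3-\frac3m\,\ov D_t^2\ov H,
$$
which gives (\ref{step}). Now add these inequalities and let $m\to\infty$. The sum of the last terms tends to $\int_0^13\ov D_t^2\ov H\,dt=\ov D_1^3-\ov D^3$. \hfill$\Box$

\begin{teo}\label{index}
Let $p:S\to X$ be a surjective morphism to a curve, and let $\ov H=p^*\ov B$, where $\ov B$ is nef of positive degree. Let $\ov N$ be a bundle such that $N$ is nef, $N^2>0$, and $\ov N+\ov H$ is nef. Let $\ov M$ be nef with $M^2>0$, and put $s=(N^2/M^2)^{1/2}$. Then
\begin{equation}\label{ineq}
\ov N^3\le3s^2\,\ov N\,\ov M^2-2s^3\,\ov M^3 .
\end{equation}
\end{teo}

{\it Proof.} We first show that $\delta(\ov N+c)\ge0$ for every real $c$. Put $c_0=\ov B^2/\deg B\ge0$. By the projection formula, any bundle $\ov E$ on a birational model of $S$ satisfies
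\begin{equation}\label{proj}
\ov E\,\ov H^2=c_0\,(E\cdot H).
\end{equation}

Suppose that $c\ge c_0$. Put $\ov D=\ov N+c$ and $\ov N'=\ov N+\ov H+(c-c_0)$, which is nef. By (\ref{proj}), $\ov E\,\ov D_t\ov H=\ov E(\ov N'+t\ov H)\ov H$ for every $\ov E$. This number is non-negative if $\ov E$ is effective. Applying the identity twice gives $\ov D_t^2\ov H=(\ov N'+t\ov H)^2\ov H\ge0$. By Lemma \ref{descent} and (V2),
$$
\delta(\ov N+c)\ge\delta(\ov N+\ov H+c)=0 .
$$

Suppose now that $c<c_0$. Apply Lemma \ref{descent} to $\ov N+c$, with the nef bundle $c_0-c$ in place of $\ov H$. Its hypotheses read $N^2\ge0$ and $E\cdot N\ge0$, and they hold because $N$ is nef. Hence $\delta(\ov N+c)\ge\delta(\ov N+c_0)\ge0$.

We turn to (\ref{ineq}). Adding to $\ov M$ a positive constant, which we then let tend to $0$, we may assume that $\ov M^3>0$. Replacing $\ov N$ by $\ov N+c$ adds $3cN^2$ to both sides of (\ref{ineq}). Choose $c$ so that $(\ov N+c)\ov M^2=s\ov M^3$. We must then show that $(\ov N+c)^3\le s^3\ov M^3$. By the first part, it suffices to prove that $\vol(\ov N+c)\le s^3\ov M^3$.

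We may assume that this volume is positive. Write $\ov N+c=\ov A+\ov E$ as in (V3), with $\ov A^3>0$. By (V2) and (V4), for rational $t>0$,
$$
\big((\ov M+t\ov A)^3\big)^{1/3}\ge(\ov M^3)^{1/3}+t(\ov A^3)^{1/3}.
$$
Letting $t\to0$ and using (V1), we find
$$
(\ov A^3)^{1/3}(\ov M^3)^{2/3}\le\ov A\,\ov M^2\le(\ov N+c)\ov M^2=s\ov M^3 .
$$
Thus $\ov A^3\le s^3\ov M^3$, and (V3) completes the proof. \hfill$\Box$

\section{Line bundles on $X\times X$}

Put $F=F_1+F_2$ and $P=F-\Delta$. Then $F^2=2$, $F\cdot P=0$ and $P^2=-2g$. The class $tF+P$ is nef exactly when $t\ge\tau$.

\begin{lem}\label{tau}
Let $g\ge3$.
\par 1) We have $\sqrt g\le\tau\le g$, and $\tau<g$ if $X$ is not hyperelliptic.
\par 2) We have $\tau<\sqrt g+2$ on a dense Zariski open subset of $\mathcal M_g$.
\par 3) If $X$ is a smooth plane curve of degree $d$, then $\tau\le d-1\le\sqrt{2g}+1$.
\par 4) Suppose that $T\cdot F\ge2d$ for every irreducible curve $T\subset(X\times X)_{\ov K}$ other than $\Delta$ and the fibres. Then $\tau^2\le g+g(g-1)/d$.
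\end{lem}

{\it Proof.} 1) A nef class has non-negative square, so $\tau^2\ge g$. The class $gF+P$ is the pull-back of the theta class by the sum map $X\times X\to J$. This map is finite if $X$ is not hyperelliptic, and the class is then ample.

2) Kouvidakis proved that $\tau\le g/\lfloor\sqrt g\rfloor$ for a very general curve (\cite{Ko}; see \cite{La}, \S1.5). This number is less than $\sqrt g+2$. For a rational $t$ between the two, $tF+P$ is ample on such a curve, and ampleness is an open condition.

3) For a point $o$ of the plane outside $X$, consider the divisor of pairs $(x,y)$ collinear with $o$. Removing $\Delta$ leaves an effective divisor of class $dF-\Delta$. These divisors have no common component as $o$ varies, so their class is nef. Also $2g=(d-1)(d-2)$.

4) Put $d_i=T\cdot F_i$ and $m=(d_1+d_2)/2\ge d$. The adjunction and Hurwitz formulas give $T^2\ge-(2g-2)\min(d_1,d_2)$. The Hodge index theorem, applied to $P$ and $T-d_2F_1-d_1F_2$, gives
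$$
(P\cdot T)^2\le2g(2d_1d_2-T^2)\le(F\cdot T)^2\big(g+g(g-1)/m\big).
$$
On $\Delta$ and on the fibres, $P$ has non-negative degree. \hfill$\Box$

\medskip

We now metrize these classes. After extending $K$, choose a divisor class $\xi$ with $(2g-2)\xi$ canonical, and put $j(x)=x-\xi$. Let $\ov L$ be the symmetric rigidified $\QQ$-line bundle on $J$ in the theta class, with its canonical metrics. It is nef. Put $\ov\Theta=j^*\ov L$ and $\ov\Theta_i=p_i^*\ov\Theta$. Define $\ov P$ by requiring that the pull-back of $\ov L$ by $(x,y)\mapsto j(x)+j(y)$ be $\ov\Theta_1+\ov\Theta_2+\ov P$. For rational $u$, put
$$
\ov N_u=\ov\Theta_1+\ov\Theta_2+u\ov P .
$$
Its underlying class is $gF+uP$, so $N_u^2=2g(g-u^2)$. If $u=a/b$, the theorem of the cube shows that $b^2(\ov\Theta_1+u\ov P+u^2\ov\Theta_2)$ is the pull-back of $\ov L$ by $(x,y)\mapsto bj(x)+aj(y)$. Therefore
\begin{equation}\label{nef}
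\ov N_u+(u^2-1)\ov\Theta_2\quad\text{is nef.}
\end{equation}

\begin{lem}\label{numbers}
Put $\theta=\ov\Theta^2$. Then
$$
\theta=\frac{g\,\omega_a^2}{4(g-1)},\qquad\ov P^3=\varphi-\frac{2g+1}{2g-2}\,\omega_a^2,
$$
and for all rational $u,v,w$,
$$
\ov N_u\ov N_v\ov N_w=6g\theta-4\theta(uv+vw+wu)+uvw\,\ov P^3 .
$$
\end{lem}

{\it Proof.} This computation is known \cite{Za3,dJ,W2}, and we recall it. Put $\ov\xi=\omega_a/(2g-2)$, $\ov\xi_i=p_i^*\ov\xi$ and $e=\ov\xi^2$. Let $\ov\Delta$ be the diagonal with its admissible metrics. By these references (see also \cite{Y3}, \S2), we have numerically
$$
\ov\Theta=g\ov\xi-e/2,\qquad\ov P=\ov\xi_1+\ov\xi_2-\ov\Delta-e,
$$
and, for $i,k\in\{1,2\}$,
$$
\ov\Delta\,\ov\xi_i\ov\xi_k=e,\qquad\ov\Delta^2\ov\xi_i=-(2g-2)e,\qquad\ov\Delta^3=\omega_a^2-\varphi .
$$
Also $\ov\xi_i^3=0$ and $\ov\xi_1^2\ov\xi_2=\ov\xi_1\ov\xi_2^2=e$. Expanding, we obtain $\theta=g(g-1)e$ and
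$$
(\ov\Theta_1+\ov\Theta_2)^3=6g\theta,\quad\ov P\,\ov\Theta_i\ov\Theta_k=0,\quad\ov P^2\ov\Theta_i=-2\theta,\quad\ov P^3=\varphi-\omega_a^2-6(g-1)e .
$$
The lemma follows because $\omega_a^2=4(g-1)^2e$. \hfill$\Box$

\section{Proof of Theorems \ref{teo1} and \ref{teo2}}

If $\tau=g$, Theorem \ref{teo2} is the inequality of \cite{W2}. So assume that $\tau<g$, and fix a rational number $u$ with $1<u<g/\tau$. Then $N_u$ is nef and $u<\sqrt g$. Define $s\in(0,1)$ by $s^2=N_u^2/N_1^2$. Equivalently,
\begin{equation}\label{rel}
u^2-s^2=g(1-s^2).
\end{equation}

\begin{lem}\label{main}
We have $\displaystyle\ov P^3\le6\theta\,\frac{1+s+s/g}{u+2s}$.
\end{lem}

{\it Proof.} By (\ref{nef}), Theorem \ref{index} applies with $\ov N=\ov N_u$, $\ov M=\ov N_1$ and $\ov H=(u^2-1)\ov\Theta_2$. By Lemma \ref{numbers}, its conclusion is
$$
(u^3-3s^2u+2s^3)\,\ov P^3\le6\theta\,\big(2u^2-2s^2(2u+1)+4s^3-g(1-3s^2+2s^3)\big).
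$$
With $a=u-s$ and $b=1-s$, this becomes
$$
a^2(u+2s)\,\ov P^3\le6\theta\,\big(2a^2+4sab-gb^2(1+2s)\big).
$$
Relation (\ref{rel}) says that $a^2+2sa-gb(1+s)=0$. Subtracting $b$ times this expression, we see that the last bracket equals $(1+s)a^2+s(2ab-gb^2)$. We conclude with $2ab-gb^2\le a^2/g$ and $\theta\ge0$. \hfill$\Box$

\begin{lem}\label{elem}
We have $3(u+3)(1+s+s/g)\le4(2+1/g)(u+2s)$.
\end{lem}

{\it Proof.} The right side minus the left side is
$$
(2+1/g)(u-1)-(1-s)\,\ell(u),\qquad\text{where }\ \ell(u)=7-3u-(3u+1)/g .
$$
We may assume that $\ell(u)>0$. The function $(u+1)\ell(u)$ decreases for $u\ge1$, so it is at most $8(g-1)/g$. By (\ref{rel}),
$$
(1-s)\,\ell(u)=\frac{(u^2-1)\,\ell(u)}{(g-1)(1+s)}\le\frac{8(u-1)}{g(1+s)} .
$$
It remains to see that $(2g+1)(1+s)\ge8$. This is clear for $g\ge4$. For $g=3$, the condition $\ell(u)>0$ gives $u<5/3$, hence $s>1/3$. \hfill$\Box$

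\medskip

{\it Proof of Theorem \ref{teo2}.} Lemmas \ref{numbers}, \ref{main} and \ref{elem} give
$$
\varphi-\frac{2g+1}{2g-2}\,\omega_a^2\le\frac{8\theta(2+1/g)}{u+3}=\frac4{u+3}\cdot\frac{2g+1}{2g-2}\,\omega_a^2 .
$$
Hence $\omega_a^2\ge\frac{u+3}{u+7}\cdot\frac{2g-2}{2g+1}\varphi$. Letting $u$ tend to $g/\tau$ proves the inequality. If $\tau<\sqrt g+2$, then $4\tau/(g+7\tau)\le4/\sqrt g$, so the last assertion follows from Lemma \ref{tau}. \hfill$\Box$

\medskip

{\it Proof of Theorem \ref{teo1}.} By Theorem \ref{teo2} and (\ref{wilms}),
$$
\frac{\omega_a^2}{4(g-1)}\ge\frac{g+3\tau}{g+7\tau}\cdot\frac{\varphi}{2(2g+1)}>\frac{2g+6\tau}{g+7\tau}\,\epsilon_g .
$$
Now apply (\ref{zhang}). \hfill$\Box$

\section{A tower of \'etale covers}

Put $n=2^{72}$. Let $C$ be the hyperelliptic curve over $\QQ$, of genus $g_0=n-1$, defined by
$$
y^2=\prod_{i=1}^nf_i(x),\qquad f_i(x)=(x-i)(x-i-4n).
$$
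Its Weierstrass points are rational, and it has good reduction at every prime $p>5n$. Put $t=1/x$. Since $\sqrt{1-4T}\in\ZZ[[T]]$, the expansion
\begin{equation}\label{branch}
yt^n=\prod_{i=1}^n(1-it)\sqrt{1-\frac{4nt}{1-it}}\ \in\ 1+t\ZZ[[t]]
\end{equation}
defines a branch of $C$ through a rational point $O$ at infinity.

Let $C^{\an}$ be the Berkovich curve of $C$ over $\CC_2$. It retracts onto a finite graph, so its topological fundamental group is free, of some rank $r$.

\begin{lem}\label{rank}
We have $r\ge g_0$.
\end{lem}

{\it Proof.} The divisor of $f_i$ on $C$ is divisible by $2$, so $\sqrt{f_i}$ defines an \'etale double cover. A product of distinct $f_i$ is a square on $C_{\CC_2}$ only if it is empty or contains all of them. These covers therefore generate a connected Galois cover with group $(\ZZ/2)^{g_0}$. It suffices to show that each of them splits locally on $C^{\an}$.

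On the open set $U_i=\{|x-i|>|n|\}$, the function
$$
f_i=(x-i)^2\Big(1-4\,\frac n{x-i}\Big)
$$
is the square of a meromorphic function. Hence $f_i=y^2/\prod_{k\ne i}f_k$ is also a square on $\bigcap_{k\ne i}U_k$. The integers $1,\dots,n$ are distinct modulo $n$, so the complements of the $U_k$ are pairwise disjoint. Thus $U_i$ and $\bigcap_{k\ne i}U_k$ cover $C^{\an}$. \hfill$\Box$

\begin{prop}\label{tower}
For every $k\ge0$ there is a geometrically connected Galois \'etale cover $Y\to C$ over $\QQ$, of degree $2^k$, such that:
\par 1) all the points above $O$ are rational;
\par 2) over $\CC_2$, the map $Y^{\an}\to C^{\an}$ is a topological covering.
\end{prop}

{\it Proof.} Let $\Pi$ be the maximal pro-$2$ quotient of $\pi_1(C_{\ov\QQ},O)$. It has $2g_0$ generators $x_1,\dots,x_{2g_0}$. Fix an embedding of $\ov\QQ$ in $\CC_2$. Finite topological coverings of $C^{\an}$ are algebraic \'etale covers, so they define a surjection $\Pi\to\Lambda$ onto a free pro-$2$ group of rank $r$.

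The rational point $O$ gives an action of $G_\QQ=\mathrm{Gal}(\ov\QQ/\QQ)$ on $\Pi$. Let $\Gamma$ be its image in $\mathrm{Aut}(\Pi)$. The Frattini quotient of $\Pi$ is the $2$-torsion of the Jacobian, on which $\Gamma$ acts trivially. Hence $\Gamma$ is a pro-$2$ group. By Grothendieck's specialization theorem (\cite{SGA}, Expos\'e X), the action is unramified at the primes $p>5n$.

Let $\nu$ be the number of primes up to $5n$. A quadratic field unramified at the other primes is generated by the square root of a product of these primes and possibly $-1$. Thus $\mathrm{Hom}(\Gamma,\ZZ/2)$ has dimension at most $\nu+1$, and $\Gamma$ has topological generators $\gamma_0,\dots,\gamma_\nu$. By \cite{RS},
$$
\nu<1.26\cdot\frac{5n}{\log(5n)}<0.123\,n,
$$
so that $8(\nu+1)\le g_0$.

Let $G$ be the quotient of $\Lambda$ by the closed normal subgroup generated by the images of the elements $\gamma_l(x_i)x_i^{-1}$. These elements lie in the Frattini subgroup. So $G$ has a minimal presentation with $r$ generators, and the number of relations is at most
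$$
2g_0(\nu+1)\le g_0^2/4\le r^2/4 .
$$
A non-trivial finite $p$-group with $r$ minimal generators needs more than $r^2/4$ relations, by the Golod--Shafarevich inequality (\cite{NSW}, Theorem 3.9.7). Hence $G$ is infinite, and it has a quotient of order $2^k$ for every $k$.

Let $q:\Pi\to G$ be the projection. The homomorphisms $q\circ\gamma_l$ and $q$ agree on the $x_i$. It follows that $q\circ\gamma=q$ for all $\gamma\in\Gamma$. Therefore $q$ extends to a homomorphism
$$
\pi_1(C_\QQ,O)=\pi_1(C_{\ov\QQ},O)\rtimes G_\QQ\longrightarrow G
$$
which is trivial on $G_\QQ$. A quotient of $G$ of order $2^k$ now defines $Y$. It is geometrically connected because $q$ is surjective. Property 1 holds because $G_\QQ$ is killed, and property 2 because $q$ factors through $\Lambda$. \hfill$\Box$

\section{Proof of Theorem \ref{teo3}}

Let $Y$ be as in Proposition \ref{tower}. Its genus is $g=2^k(g_0-1)+1$. Choose a number field $K$ over which $Y$ has a stable model $\mathcal Y$, and put $\mathcal E=H^0(\mathcal Y,\omega_{\mathcal Y/O_K})$. Then $h_F(Y)$ is the normalized Arakelov degree of $\det\mathcal E$. At each point $Q$ above $O$, the function $t$ is a local parameter. We expand $\eta\in\mathcal E$ there as
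$$
\eta=\sum_{m\ge0}c_{Q,m}(\eta)\,t^m\,dt .
$$

\begin{lem}\label{integral}
The linear forms $c_{Q,m}$ map $\mathcal E$ into $O_K$.
\end{lem}

{\it Proof.} Fix a prime $p$ and an embedding of $K$ in $\CC_p$. By (\ref{branch}), the open disc $|t|<1$ lifts to an open disc of $C^{\an}_{\CC_p}$ through $O$. The cover $Y$ splits over this disc. For odd $p$, this is because a disc has no non-trivial Galois \'etale cover of degree prime to $p$ (\cite{Be}, Theorem 6.3.2). For $p=2$ it follows from property 2, since a disc is simply connected. We obtain an open disc $D\subset Y^{\an}_{\CC_p}$ through $Q$, with coordinate $t$.

An open disc does not meet the skeleton of the stable model (\cite{BPR}, \S4). Hence $D$ lies in the residue disc of a smooth point of some semistable model of $Y$ over $O_{\CC_p}$. The module of sections of the dualizing sheaf is the same for all semistable models. If $z$ is a coordinate on the residue disc, we therefore have $\eta=a(z)\,dz$ with $a\in O_{\CC_p}[[z]]$. On $D$ we have $|z|<1$, so $z=z(t)\in O_{\CC_p}[[t]]$. Thus $a(z(t))z'(t)$ has integral coefficients. \hfill$\Box$

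\begin{lem}\label{arch}
At every complex place, the form $c_{Q,m}$ has norm at most $\sqrt{m+1}\,(5n)^{m+1}$.
\end{lem}

{\it Proof.} Put $R=1/(5n)$. The map $t:Y\to\mathbb P^1$ is unramified over the disc $|t|<R$, which therefore lifts to a disc through $Q$. Integrating over it gives
$$
\frac i2\int_Y\eta\wedge\ov\eta\ \ge\ \frac{\pi R^{2m+2}}{m+1}\,|c_{Q,m}(\eta)|^2 .
$$
\hfill$\Box$

\medskip

{\it Proof of Theorem \ref{teo3}.} A non-zero differential on $Y$ has $2^k(2g_0-2)$ zeros. It cannot vanish to order $2g_0-1$ at each of the $2^k$ points $Q$. So we can choose $g$ linearly independent forms $c_{Q,m}$ with $m+1\le2g_0-1=2n-3$.

By Lemma \ref{integral}, their exterior product is a non-zero element of $\det\mathcal E^\vee$. By Lemma \ref{arch} and Hadamard's inequality, its norm at each complex place is at most $(5n)^{(2n-2)g}$. Hence
$$
h_F(Y)\le(2n-2)\,g\log(5n)\le10^{24}g .
$$
Inequality (\ref{noether}) then gives $\omega_a^2(Y)\le24n\,g\log(5n)<10^{25}g$. If $(2g-2)D_0$ is canonical, Zhang's upper bound, recalled after (\ref{zhang}), gives
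$$
\liminf_{x\in Y(\ov\QQ)}h_{NT}(x-D_0)\le\frac{\omega_a^2(Y)}{2g-2}<10^{25}.
$$
This proves the theorem. \hfill$\Box$

\end{document}
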